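\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\K}{\mathcal K}
\newcommand{\St}{\mathcal S}
\newcommand{\Ly}{\mathcal L}
\newcommand{\Rem}{\mathcal R}
\newcommand{\norm}[1]{\|#1\|}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\begin{document}

\title{At Most One Aggregate Survives in Aggregation Equations and Patlak-Keller-Segel Models with Short-Range Attraction}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the large time behavior of aggregation equations with diffusion $\Delta u^m$, $1<m<2$, on $\R^d$, $d\ge3$, when the attraction decays exponentially or like a sufficiently large power. We prove that every global bounded solution converges uniformly, up to translation, either to zero or to the set of radially decreasing stationary states of one fixed mass. Thus two aggregates cannot coexist for all time, even if their mutual attraction is exponentially small. No symmetry, smallness or moment condition is imposed. For the Patlak-Keller-Segel (PKS) model with the Bessel potential and $2-2/d<m<2$, every solution converges, up to translation, to a single stationary profile.
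\end{abstract}

\section{Introduction}
Cells which follow a chemical signal, and animals which form swarms, gather into compact groups. A standard description of this process balances nonlocal attraction against a density dependent pressure \cite{TBL,CCY}:
\begin{equation}\label{AE}
u_t+\nabla\cdot(u\nabla\K*u)=\Delta u^m\qquad\text{in }(0,\infty)\times\R^d .
\end{equation}
The attraction usually has a limited range. In the PKS model with a degrading signal, for instance, $\K$ is the Bessel potential, which decays exponentially. Bedrossian, Rodr\'iguez and Bertozzi \cite{BRB} developed the well-posedness theory of \eqref{AE} for general kernels and diffusions. Extending work of Sugiyama \cite{Sug}, they showed that in subcritical problems all solutions are global and uniformly bounded. This paper asks what these solutions eventually look like.

Stationary states are fairly well understood. They can be obtained by minimization \cite{B1,Kaib}, and Carrillo, Hittmeir, Volzone and Yao \cite{CHVY} proved that all of them are radially decreasing. They are determined by their mass if $m\ge2$, but not in general if $m<2$ \cite{DYY}. Less is known about the dynamics. Small solutions of critical and supercritical problems spread like solutions of the porous medium equation \cite{LS,B2}. Convergence to equilibrium for large data is known for the logarithmic kernel in the plane \cite{CHVY}, for radial solutions with the Newtonian kernel \cite{KY}, and for certain long-range kernels in one dimension with $m>2$ \cite{Shu1,Deng}. See also \cite{Shu2} for tightness of radial solutions in the plane. These large data results all rest on confinement of the mass.

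For short-range kernels and $m<2$, diffusion dominates at low densities and the mass need not be confined. Compactness and the theorem of \cite{CHVY} show only that a solution splits into finitely many aggregates, whose mutual distances tend to infinity, and a diffuse remainder. The difficulty is to count the aggregates. With the Bessel potential, two of them at distance $L$ attract with a force of about $e^{-L}$, so finiteness of the energy dissipation is compatible with $L\sim\log t$. Each aggregate also exchanges mass with the remainder, and this can displace it much faster than the attraction does.

We prove that at most one aggregate survives. The mechanism is the transience of diffusion in $d\ge3$: the remainder cannot exert pressure between the aggregates without losing mass to infinity. We quantify this with a superharmonic test function built from the capacitary potential of balls that follow the aggregates. Adding a logarithmic measure of the size of the configuration gives an almost monotone functional, which would diverge if two aggregates separated. Moving cut-offs and localized centers of mass are familiar from vortex dynamics \cite{MP} and multi-soliton theory \cite{MMT}. The graded weights in Lemma \ref{lem:Nbody} were suggested by an argument for consensus systems in \cite{HT}.

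\medskip\noindent
{\it Outline of Paper.} The rest of this section gives the assumptions and results. Section \ref{sec:dec} decomposes a solution into aggregates. Section \ref{sec:wt} proves the weighted estimates, and Section \ref{sec:mot} derives equations of motion for the aggregates. The theorems are proved in Section \ref{sec:conv}.

\subsection{Definitions and Assumptions}
Throughout, $d\ge3$, $1<m<2$, and
\[
m'=\frac m{m-1}>2,\qquad \beta=d(m-1).
\]
As in \cite{BRB}, a kernel $\K(x)=k(|x|)\in W^{1,1}_{loc}$ is \emph{admissible} if it is $C^3$ away from the origin, $k$ is non-increasing, $k''$ and $k'/r$ are monotone near $0$, and $|D^3\K|\lesssim|x|^{-d-1}$.

\begin{definition}[Short-Range Kernel]
An admissible kernel is \emph{short-range} if $k'<0$ on $(0,\infty)$ and one of the following holds:
\begin{itemize}
\item[\textbf{(A)}] $r^{-1-\lambda}\lesssim|k'(r)|\lesssim r^{-1-\lambda}$ for $r\ge1$, with some $\lambda>\beta$;
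\item[\textbf{(E)}] $r^{-\gamma}\log|k'(r)|\to-b$ as $r\to\infty$, with some $b>0$ and $0<\gamma\le1$.
\end{itemize}
\end{definition}

The condition $\lambda>\beta$ says exactly that diffusion dominates at large scales under the mass preserving scaling. The Bessel potential, which is the fundamental solution of $1-\Delta$, satisfies \textbf{(E)}.

We normalize $k(\infty)=0$. In case \textbf{(E)} we let $\lambda$ be any fixed number larger than $d$. Admissibility gives $|k'|\lesssim r^{1-d}$, so $\lambda\ge d-2$. With $H(x)=|x||\nabla\K(x)|$ we therefore have
\begin{equation}\label{Kbd}
\K(x)+H(x)\lesssim|x|^{-s}\qquad\text{for all }x\ne0\text{ and } d-2\le s\le\lambda .
\end{equation}
We fix an exponent $\nu\in[d-2,\lambda]$ with $\beta<\nu<d$.

Solutions are the weak solutions of \cite{BRB}, with $0\le u_0\in L^1\cap L^\infty$. They are unique, continuous in time with values in $L^p$ for $1\le p<\infty$, and conserve the mass $M$. For almost every $t$,
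\begin{equation}\label{EDI}
\mathcal F(u(t))+\int_0^t\!\!\int\frac{|\nabla u^m-u\nabla\K*u|^2}{u}\le\mathcal F(u_0),\qquad
\mathcal F(u)=\int\frac{u^m}{m-1}-\frac12\int u\,\K*u .
\end{equation}
We call $u$ \emph{globally bounded} if $u\in L^\infty((0,\infty)\times\R^d)$. This always holds when $m>2-2/d$ \cite[Theorem 7]{BRB}. For $\psi\in W^{2,\infty}$ the weak formulation gives
\begin{equation}\label{WF}
\frac d{dt}\int\psi u=\int u^m\Delta\psi+\frac12\iint(\nabla\psi(x)-\nabla\psi(y))\cdot\nabla\K(x-y)\,u(x)u(y)\,dx\,dy .
\end{equation}

\begin{definition}[Stationary States]
A \emph{stationary state} is a function $0\le U\in L^1\cap L^\infty$ with $\nabla U^m=U\nabla\K*U$ in distributions. We write $\St(M')$ for the set of radial non-increasing stationary states of mass $M'$, and $\St=\bigcup_{0<M'\le M}\St(M')$.
\end{definition}

We use two further results.
\begin{itemize}
\item[\textbf{(S)}] Every stationary state is a translate of a radial non-increasing function \cite[Theorem 2.2]{CHVY}. The hypotheses there hold because $0<-k'\lesssim r^{1-d}$.
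\item[\textbf{(H)}] A bounded non-negative weak solution of $u_t+\nabla\cdot(u\vec v)=\Delta u^m$ with bounded $\vec v$ satisfies an interior H\"older estimate depending only on $d$, $m$ and these bounds \cite[Theorem 4.1]{KZ}. Hence a globally bounded solution of \eqref{AE} is uniformly continuous on $[1,\infty)\times\R^d$.
\end{itemize}

\subsection{Summary of Results}

\begin{theorem}[At Most One Aggregate]\label{thm:one}
Let $d\ge3$ and $1<m<2$, let $\K$ be short-range, and let $u$ be a globally bounded solution of \eqref{AE}. Then either $\norm{u(t)}_\infty\to0$, or there are $M_\infty\in(0,M]$ and a continuous path $a(t)$ in $\R^d$ such that
\[
\lim_{t\to\infty}\ \inf_{U\in\St(M_\infty)}\norm{u(t)-U(\cdot-a(t))}_\infty=0 .
\]
Moreover, $|a(t)|=o(t^{1/(2+\lambda)})$ in case \textbf{(A)}, and $|a(t)|=o(t^\epsilon)$ for every $\epsilon>0$ in case \textbf{(E)}.
\end{theorem}

For the subcritical PKS model, boundedness is automatic and the limit is a single profile.

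\begin{theorem}[Convergence for PKS]\label{thm:pks}
Let $d\ge3$ and $2-2/d<m<2$, and let $\K$ be the Bessel potential. For every $0\le u_0\in L^1\cap L^\infty$ there are a radial non-increasing stationary state $U$, possibly zero, and a path $a(t)$ such that
\[
\lim_{t\to\infty}\norm{u(t)-U(\cdot-a(t))}_p=0\qquad\text{for all }1<p\le\infty,
\]
and $|a(t)|=o(t^\epsilon)$ for every $\epsilon>0$.
\end{theorem}

\begin{remark}
Uniform decay implies $\mathcal F(u(t))\to0$. So if $\mathcal F(u_0)<0$, exactly one aggregate survives. Since $m<2$, this applies in Theorem \ref{thm:pks} to every large multiple of any nonzero initial datum, however many bumps it has and however far apart they are.
\end{remark}

\begin{remark}
We do not assert that $M_\infty=M$. The limit profiles are not assumed to be stable, nondegenerate or compactly supported, so the theorems include solutions on the threshold between spreading and aggregation.
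\end{remark}

\subsection{Properties of Stationary States}
The following two lemmas are proved in Appendix \ref{apx:st}.

\begin{lemma}\label{lem:st}
There are $\epsilon_0,C>0$ such that every $U\in\St$ satisfies $U(0)\ge4\epsilon_0$ and $U(x)\le C|x|^{-\nu/(m-1)}$. Here $\nu/(m-1)>d$.
\end{lemma}

\begin{lemma}\label{lem:count}
For the Bessel potential and $2-2/d<m<2$, each set $\St(M')$ is at most countable.
\end{lemma}

\section{Decomposition into Aggregates}\label{sec:dec}
From now on $u$ is as in Theorem \ref{thm:one}. This section is a standard compactness argument.

\begin{lemma}\label{lem:lim}
Let $t_n\to\infty$ and $z_n\in\R^d$. A subsequence of $u(t_n,z_n+\cdot)$ converges locally uniformly to zero or to a translate of an element of $\St$.
\end{lemma}
\begin{proof}
By \textbf{(H)}, a subsequence of $u_n(s,x)=u(t_n+s,z_n+x)$ converges locally uniformly on $[0,1]\times\R^d$. The limit $U$ is bounded and has mass at most $M$. Since $\nabla\K$ is locally integrable and vanishes at infinity, $\nabla\K*u_n\to\nabla\K*U$ locally uniformly. The free energy is bounded below along $u$, so \eqref{EDI} gives $\nabla u_n^m-u_n\nabla\K*u_n\to0$ in $L^2((0,1)\times\R^d)$. Hence $U$ is independent of $s$ and is a stationary state. Now apply \textbf{(S)}.
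\end{proof}

\begin{proposition}[Decomposition]\label{prop:dec}
There are an integer $N\ge0$, constants $R_*,\mu_0>0$, and continuous paths $a_1,\dots,a_N$, defined for large $t$, with the following properties. Put $\rho_a(t,x)=\min_j|x-a_j(t)|$, which is $\infty$ if $N=0$.
\begin{itemize}
\item[(i)] $|a_i(t)-a_j(t)|\to\infty$ for $i\ne j$, and $\int_{B(a_j(t),R_*)}u(t)\ge\mu_0$.
\item[(ii)] Every sequence $t_n\to\infty$ has a subsequence along which each $u(t_n,a_j(t_n)+\cdot)$ converges locally uniformly to an element of $\St$.
\item[(iii)] $\lim_{R\to\infty}\limsup_{t\to\infty}\sup_{\{\rho_a\ge R\}}u(t)=0$.
\end{itemize}
\end{proposition}
\begin{proof}
Choose $R_0$ so that all $U\in\St$ satisfy $U<\epsilon_0$ outside $B(0,R_0/2)$, and let $\Omega(t)=\{u(t)\ge\epsilon_0\}$. Lemmas \ref{lem:st} and \ref{lem:lim} imply two facts, for any $R'$ and all sufficiently large $t$. No two points of $\Omega(t)$ have distance in $(2R_0,R']$, and each point of $\Omega(t)$ is within $R_0$ of a point where $u>3\epsilon_0$.

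So for large $t$ the set $\Omega(t)$ splits into groups of diameter at most $2R_0$, whose mutual distances exceed $10R_0$ and tend to infinity. By \textbf{(H)}, the unit neighborhood of each group carries mass at least some $\mu_0>0$. In particular there are finitely many groups.

If $|t-s|$ is small, then $\norm{u(t)-u(s)}_\infty<\epsilon_0$. Each group at time $t$ then meets exactly one group at time $s$, and conversely. Thus the number $N$ of groups is constant, and they can be labelled consistently. Let $a_j(t)$ be the barycenter of $(u(t)-2\epsilon_0)_+$ on the $j$-th group. It is continuous, because $\{u(s)>2\epsilon_0\}\subset\Omega(t)$ for $s$ near $t$. This gives (i) with $R_*=2R_0+1$.

A limit of $u(t_n,a_j(t_n)+\cdot)$ is nonzero, and by symmetry it is centered at the origin. This gives (ii). Finally, if $u(t_n,z_n)\ge\epsilon>0$ with $t_n\to\infty$, then Lemmas \ref{lem:st} and \ref{lem:lim} show that $z_n$ stays at bounded distance from $\Omega(t_n)$. This gives (iii).
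\end{proof}

If $N=0$, then (iii) says that $\norm{u(t)}_\infty\to0$. We assume from now on that $N\ge1$. The constants $c,C>0$ may depend on $d$, $m$, $\K$, $\lambda$, $M$, $\sup u$, $N$ and $\mu_0$. They do not depend on the parameters $\eta,R,R_1,T,t_0$ introduced below, except as shown by a subscript.

\section{Weighted Estimates}\label{sec:wt}
Since $m'>2$, we can fix $\delta\in(0,1/20)$ with $m'(1-\delta)>2+10\delta$. A \emph{configuration} consists of points $\mathbf x=(x_1,\dots,x_N)$ and a radius $\ell\ge1$ with
\[
|x_i-x_j|\ge(2+8\delta)\ell\qquad(i\ne j).
\]
We write $B_j=B(x_j,\ell)$ and $\rho(x)=\min_j|x-x_j|$. For exponential kernels it is essential that the balls are allowed to nearly touch.

In case \textbf{(E)}, the choice of $\delta$ lets us fix $\sigma<bm'$ and $b_1$ with
\[
b(2+10\delta)^\gamma<b_1<\min\{\sigma(1-\delta)^\gamma,\ 3^\gamma b\}.
\]
Define the weight $w=W(\rho)$, where $W(r)=(\ell/r)^{5/2}$ for $r\ge\ell$. The values of $W$ for $r\le\ell$, and an error term $E=E(\ell)$, are given by
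\[
\begin{array}{lll}
W(r)=(2r/\ell-1)_+^{\lambda m'},&\quad E=\ell^{-\lambda-\kappa}&\quad\text{in case \textbf{(A)}},\\[3pt]
W(r)=e^{-\sigma(\ell-r)^\gamma},&\quad E=e^{-b_1\ell^\gamma}&\quad\text{in case \textbf{(E)}}.
\end{array}
\]
Here $\kappa\in(0,1)$ is a fixed constant, small enough for Lemmas \ref{lem:int} and \ref{lem:agg}. In both cases $w\le E$ on $\{\rho\le\delta\ell\}$, and
\begin{equation}\label{Eprop}
E\le C\ell^{-\lambda-\kappa},\qquad E=o\Big(\ell\min_{2\ell\le r\le(2+10\delta)\ell}|k'(r)|\Big)\quad\text{as }\ell\to\infty .
\end{equation}
Let $\omega=\min(1,\ell/\rho)^{1/2}$. Let $\tilde w$ equal $w$ on $\{\rho\le\ell\}$ and $\omega$ elsewhere. The weighted pressure and weighted mass are
\[
P=\int wu^m,\qquad J=\int\tilde wu .
\]

\begin{lemma}[Interpolation]\label{lem:int}
If $0\le v\le C\ell^{-1-\lambda}$, then $v\ell J\le C\ell^{-\kappa}(P+v\ell)$.
\end{lemma}
\begin{proof}
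For $\Lambda\ge1$ we have $\tilde w\le\Lambda^2w$ on $\{\rho\le\Lambda\ell\}$. H\"older's inequality gives
\[
J\le C\Lambda^{2+d/m'}(\ell^\beta P)^{1/m}+M\Lambda^{-1/2}.
\]
Optimize in $\Lambda$ if $\ell^\beta P\le1$, and use $J\le M$ otherwise. This yields $J\le C(\ell^\beta P)^\vartheta$ for some $\vartheta\in(0,1)$. Therefore
\[
v\ell J\le C(v\ell^{1+\beta})^\vartheta(v\ell)^{1-\vartheta}P^\vartheta\le C\ell^{-\vartheta(\lambda-\beta)}(v\ell+P).\qedhere
\]
\end{proof}

The next lemma says that, away from the aggregates, attraction is dominated by pressure up to the error $E$.

\begin{lemma}[Aggregation at Low Density]\label{lem:agg}
If $u\le\eta\le1$ on $\{\rho\ge\delta\ell\}$, then
\[
\int wu\,H*u\le C\eta^\kappa P+CP^{1/m}E^{1/m'} .
\]
In particular, the left side is at most $C(P+E)$.
\end{lemma}
\begin{proof}
By H\"older's inequality it suffices to show that $\norm{w^{1/m'}H*u}_{m'}\le C\eta^\kappa P^{1/m'}+CE^{1/m'}$.

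\emph{Case} \textbf{(E)}. Since $\rho$ is $1$-Lipschitz and $r^\gamma$ is subadditive,
\[
w(x)\le w(y)\,e^{\sigma|x-y|^\gamma}(1+|x-y|)^{5/2}.
\]
Hence $w^{1/m'}H*u\le H_1*(w^{1/m'}u)$, where $H_1(z)=H(z)e^{\sigma|z|^\gamma/m'}(1+|z|)^{5/2}$. This kernel is integrable because $\sigma<bm'$. By Young's inequality,
\[
\int w(H*u)^{m'}\le C\int wu^{m'}\le C\eta^{m'-m}P+CE .
\]

\emph{Case} \textbf{(A)}. Suppose $s=\rho(x)-\ell/2>0$. For $|y-x|\le s/2$ we have $w(x)\le Cw(y)$. For all other $y$, \eqref{Kbd} gives $H(x-y)\le Cs^{-\lambda}$. Thus
\[
w^{1/m'}H*u\le C|\cdot|^{-\nu}*(w^{1/m'}u)+CMw^{1/m'}s^{-\lambda}.
\]
For the last term, $\int_{\{s>0\}} ws^{-\lambda m'}\le C\ell^{d-\lambda m'}\le CE$, since $\lambda(m'-1)>d$.

For the other term write $w^{1/m'}u=(wu^m)^{1/m'}u_1^{2-m}$, where $u_1=u\mathbf 1_{\{\rho\ge\ell/2\}}\le\eta$. The Hardy-Littlewood-Sobolev inequality applies because $1/m'<\nu/d<1$. Together with H\"older's inequality, it bounds the $L^{m'}$ norm of this term by $CP^{1/m'}\norm{u_1^{2-m}}_{d/(d-\nu)}$. Since $\nu>\beta$, we have $(2-m)d/(d-\nu)>1$, so the last norm is at most $C\eta^\kappa$.
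\end{proof}

Call $\psi\in W^{2,\infty}$ \emph{adapted} if $|D^2\psi|\le C\ell^{-2}w$ and $|\nabla\psi|\le C\ell^{-2}(\ell+\rho)w$. Such a function satisfies
\begin{equation}\label{comm}
|\nabla\psi(x)-\nabla\psi(y)|\le C\ell^{-2}|x-y|\,(w(x)+w(y)).
\end{equation}
To see this, let $\rho(x)\ge\rho(y)$. If $|x-y|\ge\delta(\ell+\rho(x))$, use the bound on $\nabla\psi$. Otherwise use the bound on $D^2\psi$, noting that $w\le Cw(x)$ on the segment $[x,y]$. Indeed, if $\rho(x)\le\ell$, the segment lies in one ball $\overline{B_j}$ and $\rho\le\rho(x)$ along it. If $\rho(x)>\ell$, then $\rho\ge\rho(x)/2$ along it.

By \eqref{comm}, the double integral in \eqref{WF} is bounded by $C\ell^{-2}\int wu\,H*u$ for adapted $\psi$. Our main test function is constructed in Appendix \ref{apx:test}. The construction uses $d\ge3$.

\begin{lemma}[Superharmonic Test Function]\label{lem:test}
Each configuration has an adapted function $\Gamma$ such that
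\begin{itemize}
\item[(a)] $c\omega\le\Gamma\le C\omega$ on $\R^d$, and $|\Gamma-1|\le Cw$ on $\{\rho\le\ell\}$;
\item[(b)] $\Delta\Gamma\le-c\ell^{-2}w$;
\item[(c)] $\Gamma(x)$ is locally Lipschitz in $(\mathbf x,\ell)$, with local Lipschitz constant at most $C\tilde w(x)/\ell$.
\end{itemize}
\end{lemma}

\section{Motion of the Aggregates}\label{sec:mot}
\subsection{Centers and Radii}
For $\mathbf y\in(\R^d)^N$ let $L(\mathbf y)=\min_{i\ne j}|y_i-y_j|$, with $L=\infty$ if $N=1$. We choose parameters in the following order.

First, $\eta>0$ is small. Next, $R\ge R_*$ is so large that $N\int_{|x|\ge R}U\le\eta^2/2$ for all $U\in\St$, and that $u\le\eta$ on $\{\rho_a\ge R\}$ for all large $t$. Then $R_1$ is large, depending on $\eta$ and $R$. Finally, $T$ is so large that for $t\ge T$,
\begin{equation}\label{late}
u\le\eta\ \text{ on }\{\rho_a\ge R\},\qquad L(\mathbf a(t))\ge3R_1,\qquad
\int_{\{\rho_a\ge R\}}\min(1,R_1/\rho_a)^{1/2}u\le\eta^2 .
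\end{equation}
The last condition can be met by Proposition \ref{prop:dec}(ii), because the weight in it vanishes at infinity. We call the balls $B(a_j,R)$ the \emph{cores}. Their masses $\mu_j(t)=\int_{B(a_j,R)}u$ lie in $[\mu_0,M]$.

Let $t_0\ge T$, to be chosen in Section \ref{sec:conv}. Define $\ell_0(t)$ by $\dot\ell_0=\ell_0^{-1-\lambda}$, $\ell_0(t_0)=R_1$, and put
\[
\ell(t,\mathbf y)=\min\Big\{\ell_0(t),\frac{L(\mathbf y)}{2+8\delta}\Big\},\qquad
\ell_a=\ell(t,\mathbf a(t)),\qquad
h(t)=\int_{\{\rho_a\ge R\}}\min(1,\ell_a/\rho_a)^{1/2}u .
\]
Then $\ell_a\ge R_1$. The function $h$ measures the diffuse mass near the aggregates. It is continuous, and $h(t_0)\le\eta^2$. Let $[t_0,t_1)$ be the maximal interval on which $h<\eta$.

Fix a smooth cut-off $0\le\chi\le1$ which equals $1$ on $[0,1+\delta]$ and $0$ on $[1+3\delta,\infty)$.

\begin{lemma}[Centers]\label{lem:cen}
On $[t_0,t_1)$ there is a locally Lipschitz path $\mathbf x(t)$ such that, with $\ell=\ell(t,\mathbf x(t))$, $\chi_j=\chi(|x-x_j|/\ell)$ and $M_j=\int\chi_ju$,
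\begin{equation}\label{cen}
\int(x-x_j)\chi_ju=0,\qquad|x_j-a_j|\le R+Ch\ell_a,\qquad0\le M_j-\mu_j\le Ch .
\end{equation}
Moreover $\ell_a/2\le\ell\le2\ell_a$, and the $j$-th core lies in $B(x_j,\delta\ell)$.
\end{lemma}
\begin{proof}
Let $Q_t=\{\mathbf y:\max_j|y_j-a_j|\le\delta\ell_a/4\}$. On $Q_t$ we have $|\ell(t,\mathbf y)-\ell_a|\le\delta\ell_a/4$, and the $j$-th core lies in $B(y_j,\delta\ell(t,\mathbf y))$. Set
\[
Z_j(t,\mathbf y)=\int(x-y_j)\,\chi\big(|x-y_j|/\ell(t,\mathbf y)\big)\,u(t,x)\,dx .
\]
The cores contribute $\mu_j(\bar a_j-y_j)$, where $\bar a_j$ is the center of mass of the $j$-th core. The remaining part of $Z_j$ is bounded by $Ch\ell_a$ and is $Ch$-Lipschitz in $\mathbf y$.

Hence $\mathbf y\mapsto(y_j+Z_j/\mu_j)_j$ is a contraction of $Q_t$ into the concentric set of half the size. Its fixed point $\mathbf x(t)$ satisfies \eqref{cen}, and $|\mathbf y-\mathbf x(t)|\le C|Z(t,\mathbf y)|$ on $Q_t$. For $s$ near $t$ we may take $\mathbf y=\mathbf x(s)$ here. By \eqref{WF}, $Z$ is locally Lipschitz in $t$, and therefore so is $\mathbf x$.
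\end{proof}

We apply Section \ref{sec:wt} to the configuration $(\mathbf x(t),\ell)$ and write $L=L(\mathbf x(t))$. By \eqref{late}, the hypothesis of Lemma \ref{lem:agg} holds. Since $\omega$ is comparable to the weight in $h$,
\begin{equation}\label{Jsmall}
J\le Ch+ME\le C\eta .
\end{equation}

\subsection{Equations of Motion}
For $i\ne j$ define
\[
F_{ij}=\int_{B_i}\int_{B_j}\nabla\K(x-y)u(x)u(y)\,dy\,dx,\qquad
f_{ij}=\int_{B_i}\int_{B_j}|\nabla\K(x-y)|u(x)u(y)\,dy\,dx,
\]
and let $f=\max f_{ij}$, with $f=0$ if $N=1$. For $x\in B_i$ and $y\in B_j$, the vector $y-x$ differs from $x_j-x_i$ by at most $2\ell\le|x_i-x_j|/(1+4\delta)$. Therefore
\begin{equation}\label{force}
F_{ij}=-F_{ji},\qquad|F_{ij}|\le f_{ij}\le C\ell^{-1-\lambda},\qquad F_{ij}\cdot(x_j-x_i)\ge cf_{ij}|x_i-x_j| .
\end{equation}
If $N\ge2$, the cores of a closest pair give
\begin{equation}\label{flow}
f\ge\mu_0^2\min_{|r-L|\le2\delta\ell}|k'(r)| .
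\end{equation}
On the other hand, $f_{ij}\le M^2\sup_{r\ge c|x_i-x_j|}|k'(r)|$. By \textbf{(A)} or \textbf{(E)}, there is thus a fixed non-increasing function $\zeta$, vanishing at infinity, with
\begin{equation}\label{far}
f_{ij}\le\zeta(|x_i-x_j|/L)\,f .
\end{equation}
Finally, put
\[
Y=\int\Gamma u,\qquad v_0=f+\ell^{-1-\lambda}\mathbf 1_{\{\ell=\ell_0\}},\qquad\Rem=E+\ell^{1-\kappa}v_0 .
\]

\begin{proposition}[Equations of Motion]\label{prop:mot}
Almost everywhere on $[t_0,t_1)$,
\begin{align}
\ell\,\Big|M_i\dot x_i-\sum_{j\ne i}F_{ij}\Big|+\ell^2|\dot M_i|&\le C(P+\Rem),\label{mot}\\
\ell^2\dot Y&\le-cP+C_\eta\Rem.\label{mor}
\end{align}
\end{proposition}
\begin{proof}
Let $v=\max_j|\dot x_j|+|\dot\ell|$. When we apply \eqref{WF} to a moving test function, we add the term $\int u\,\partial_t\psi$.

\emph{Step 1: masses.} The function $\chi_i$ is adapted, and $|\partial_t\chi_i|\le Cv\tilde w/\ell$. By Lemma \ref{lem:agg},
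\begin{equation}\label{s1}
\ell^2|\dot M_i|\le C(P+E+v\ell J).
\end{equation}

\emph{Step 2: centers.} We differentiate $\int\psi u=0$, where $\psi=(x-x_i)\chi_i$. We have $|\partial_t\psi+\dot x_i\chi_i|\le Cv\tilde w$ and $|D^2\psi|\le Cw/\ell$. Also, $D\psi$ is the identity on $B_i$ and vanishes on the other balls. In the double integral in \eqref{WF} we distinguish three kinds of pairs, ordered so that $\rho(x)\ge\rho(y)$.

Pairs with $\rho(x)\le\ell$ contribute exactly $\sum_{j\ne i}F_{ij}$.

Pairs with $\ell<\rho(x)\le5\ell$ have $w(x)\ge c$. They contribute at most $C\ell^{-1}\int wu\,H*u\le C(P+E)/\ell$.

If $\rho(x)>5\ell$, only $y\in\operatorname{supp}\psi$ matter, and then $|x-y|\ge\frac35\rho(x)\ge3\ell$. In case \textbf{(E)} these pairs contribute at most $CE/\ell$, because $b_1<3^\gamma b$. In case \textbf{(A)} they contribute at most $C\ell^{-1-\lambda}J$, which is at most $C(P+E)/\ell$ by Lemma \ref{lem:int}.

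Altogether,
\begin{equation}\label{s2}
\ell\,\Big|M_i\dot x_i-\sum_{j\ne i}F_{ij}\Big|\le C(P+E+v\ell J).
\end{equation}

\emph{Step 3: the moving cut-offs.} Almost everywhere, $|\dot\ell|\le\max_j|\dot x_j|+\ell^{-1-\lambda}\mathbf 1_{\{\ell=\ell_0\}}$. For small $\eta$, \eqref{s2} and \eqref{Jsmall} therefore give $v\ell\le C(v_0\ell+P+E)$. Multiply by $J$, and apply Lemma \ref{lem:int} to $v_0$ and \eqref{Jsmall} to the other terms:
\begin{equation}\label{s3}
v\ell J\le C(\eta+\ell^{-\kappa})P+C\Rem .
\end{equation}
With \eqref{s1} and \eqref{s2} this proves \eqref{mot}.

\emph{Step 4: loss of mass.} By \eqref{WF}, \eqref{comm} and Lemmas \ref{lem:agg} and \ref{lem:test},
\[
\ell^2\dot Y\le-cP+C\eta^\kappa P+CP^{1/m}E^{1/m'}+Cv\ell J .
\]
Use \eqref{s3} and $P^{1/m}E^{1/m'}\le\eta P+C_\eta E$. Since $\eta$ is small and $\ell\ge R_1/2$ is large, \eqref{mor} follows.
\end{proof}

\subsection{A Functional for the Attracting Centers}
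The smallest distance $L$ need not decrease under attraction, since a third body can pull a pair apart. We therefore use all subsystems at once. For $S\subset\{1,\dots,N\}$ with $|S|\ge2$, let
\[
I_S=\sum_{\{i,j\}\subset S}M_iM_j|x_i-x_j|^2,\qquad G(\mathbf x,\mathbf M)=\sum_{|S|\ge2}\alpha_{|S|}\log I_S .
\]
If $N=1$, then $G=0$.

\begin{lemma}\label{lem:Nbody}
There are constants $\alpha_2,\dots,\alpha_N>0$ such that \eqref{force}, \eqref{far} and $\mu_0\le M_j\le M$ imply
\[
\sum_i\sum_{j\ne i}\frac{F_{ij}}{M_i}\cdot\nabla_{x_i}G\le-c\,\frac fL .
\]
Moreover, $|\nabla_{\mathbf x}G|\le C/L$ and $|\nabla_{\mathbf M}G|\le C$.
\end{lemma}
\begin{proof}
Let $r_S\ge L$, $M_S$ and $x_S$ be the diameter, mass and center of mass of the subsystem $S$. Then $I_S$ is comparable to $r_S^2$, and $\nabla_{x_i}I_S=2M_iM_S(x_i-x_S)$ for $i\in S$. The bounds on $\nabla G$ follow.

Let $D(S;i,j)$ be the contribution of the forces $F_{ij}$ and $F_{ji}$ to the derivative of $\log I_S$. It vanishes if $i,j\notin S$. By \eqref{force},
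\[
D(S;i,j)\le-c\frac{f_{ij}L}{r_S^2}\quad\text{if }i,j\in S,\qquad\qquad
D(S;i,j)\le C\frac{f_{ij}}{r_S}\quad\text{if }i\in S,\ j\notin S .
\]
Call these terms good and bad, respectively. By \eqref{far}, a pair with $f_{ij}=f$ has $|x_i-x_j|\le CL$. For this pair, $D(\{i,j\};i,j)\le-2c_*f/L$ with a constant $c_*>0$.

Set $\alpha_2=1$. Suppose that $\alpha_s$ has been chosen, and consider the bad terms with $|S|=s$. Those with $\max(r_S,|x_i-x_j|)\ge\Theta L$ are at most $C(\Theta^{-1}+\zeta(\Theta))f/L$. Choose $\Theta=\Theta_s$ so large that $\alpha_s$ times their sum is at most $c_*f/(NL)$.

Each remaining bad term is at most $Cf_{ij}/L$, and for it $r_{S\cup\{j\}}\le2\Theta_sL$. Hence
\[
D(S\cup\{j\};i,j)\le-c\,\Theta_s^{-2}f_{ij}/L .
\]
Each good term arises in this way from at most two bad terms. So the choice $\alpha_{s+1}=C\Theta_s^2\alpha_s$, with $C$ large, absorbs all the remaining bad terms. The good terms with $|S|=2$ are never used for this, and the total is at most $-c_*f/L$.
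\end{proof}

\section{Convergence}\label{sec:conv}

\begin{proof}(\textbf{Theorem \ref{thm:one}})
For a small constant $\epsilon>0$, independent of $\eta$, define
\[
\Ly=Y+\epsilon\,G(\mathbf x,\mathbf M)\quad\text{on }[t_0,t_1),\qquad\quad
\Ly_0=\sum_j\mu_j+\epsilon\,G(\mathbf a,\boldsymbol\mu)\quad\text{on }[T,\infty).
\]
The function $\Ly_0$ does not depend on $t_0$ and is bounded below. We choose $t_0\ge T$ with
\begin{equation}\label{t0}
\Ly_0(t_0)\le\inf_{t\ge T}\Ly_0(t)+\eta^2 .
\end{equation}

\emph{Step 1: $\Ly$ is almost decreasing.} By Lemma \ref{lem:Nbody}, \eqref{mot} and $L\ge\ell$,
\[
\dot G\le-cf/L+C\ell^{-2}(P+\Rem).
\]
Adding \eqref{mor}, we find for small $\epsilon$ that
\[
\dot\Ly\le-c\ell^{-2}P-c\epsilon f/L+C_\eta\ell^{-2}\Rem .
\]
Suppose that $\ell<\ell_0$. Then $L=(2+8\delta)\ell$ and $v_0=f$. By \eqref{Eprop} and \eqref{flow}, $\ell^{-2}\Rem=o(f/L)$ as $\ell\to\infty$. So for large $R_1$ the attraction absorbs the error.

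Suppose instead that $\ell=\ell_0$. Then
\[
\ell^{-2}\Rem\le C\ell_0^{-2-\lambda-\kappa}=C\ell_0^{-1-\kappa}\dot\ell_0,
\]
and the integral of the right side over $(t_0,\infty)$ is at most $CR_1^{-\kappa}$. Taking $R_1$ large, we conclude that
\begin{equation}\label{mono}
\Ly(t)+c\int_{t_0}^t\ell^{-2}P\le\Ly(t_0)+\eta^2\qquad\text{for }t_0\le t<t_1 .
\end{equation}

\emph{Step 2: $\Ly-\Ly_0$ measures the diffuse mass.} By Lemma \ref{lem:test}(a), the cores contribute $\sum_j\mu_j+O(E)$ to $Y$, and the rest of space contributes between $ch$ and $Ch$. By \eqref{cen} and the bounds on $\nabla G$,
\[
|G(\mathbf x,\mathbf M)-G(\mathbf a,\boldsymbol\mu)|\le C(h+R/R_1).
\]
For small $\epsilon$ and large $R_1$ it follows that
\begin{equation}\label{comp}
ch-\eta^2\le\Ly-\Ly_0\le Ch+\eta^2 .
\end{equation}

\emph{Step 3: $t_1=\infty$.} Combining \eqref{mono}, \eqref{comp} and $h(t_0)\le\eta^2$ gives
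\begin{equation}\label{key}
\Ly_0(t)+ch(t)+c\int_{t_0}^t\ell^{-2}P\le\Ly_0(t_0)+C\eta^2\qquad\text{for }t_0\le t<t_1 .
\end{equation}
By \eqref{t0}, $h\le C\eta^2\le\eta/2$ on $[t_0,t_1)$. Since $h$ is continuous, $t_1=\infty$.

\emph{Step 4: $N=1$.} If $N\ge2$, then $G(\mathbf a(t),\boldsymbol\mu(t))\to\infty$ by Proposition \ref{prop:dec}(i). This contradicts \eqref{key}. Hence $N=1$, and we put $a=a_1$. By Proposition \ref{prop:dec}(ii), (iii) and Lemma \ref{lem:st}, every sequence $t_n\to\infty$ has a subsequence along which $u(t_n,a(t_n)+\cdot)$ converges in $L^\infty(\R^d)$ to some $U\in\St$.

\emph{Step 5: the limiting mass and the center.} Now $\Ly_0=\mu_1$. By \eqref{t0} and \eqref{key}, its oscillation on $[t_0,\infty)$ is at most $C\eta^2$. By the choice of $R$, the masses of any two limit profiles differ by at most $C\eta^2$. As $\eta$ is arbitrary, they all have the same mass $M_\infty$.

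Since $N=1$, we also have $\ell=\ell_0$. By Step 1 and \eqref{key}, the function $\ell_0^{-2}(P+\Rem)$ is integrable on $(t_0,\infty)$, and by \eqref{mot} so is $|\dot x_1|/\ell_0$. As $\ell_0$ increases to infinity, $|x_1(t)|=o(\ell_0(t))$. Then \eqref{cen} gives $\limsup|a(t)|/\ell_0(t)\le C\eta$. Finally $\ell_0(t)\sim((2+\lambda)t)^{1/(2+\lambda)}$ and $\eta$ is arbitrary, so $|a(t)|=o(t^{1/(2+\lambda)})$. In case \textbf{(E)} the same argument applies to this path with any $\lambda>d$.
\end{proof}

\begin{proof}(\textbf{Theorem \ref{thm:pks}})
The solution is globally bounded and $\K$ satisfies \textbf{(E)}, so Theorem \ref{thm:one} applies. If $u$ decays, take $U=0$ and $a=0$. Otherwise the curve $t\mapsto u(t,a(t)+\cdot)$ is continuous and precompact in $L^\infty$ for large $t$. Its set of limit points is therefore a connected subset of $\St(M_\infty)$. By Lemma \ref{lem:count} it is a single point. Convergence for $1<p<\infty$ follows by interpolation with the mass.
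\end{proof}

\section{Conclusion}
When diffusion dominates at large scales and $d\ge3$, a state with several aggregates may be long-lived, but it is never permanent. The diffuse remainder can push the aggregates only while mass escapes to infinity, and the supply of mass is finite. For the subcritical PKS model with a degrading signal and $m<2$, this identifies the limit of every solution up to translation.

The method does not treat $d\le2$, Gaussian tails, $m\ge2$, or kernels for which attraction dominates at large scales. In particular it does not address the question, raised in \cite{CHVY}, of convergence for the Newtonian kernel with $m>2-2/d$. We have also not shown that $a(t)$ converges, nor described the shape of the escaping mass.

\section{Appendix}
\subsection{The Superharmonic Test Function}\label{apx:test}
\begin{proof}(\textbf{Lemma \ref{lem:test}})
Let $V$ be the capacitary potential of $\{\rho\le(1+2\delta)\ell\}$. It is continuous, equals $1$ on this set, is harmonic outside it, and vanishes at infinity. If $V_j=\min\{1,((1+2\delta)\ell/|x-x_j|)^{d-2}\}$, then
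\begin{equation}\label{cap}
\max_jV_j\le V\le\sum_jV_j .
\end{equation}
In particular $V\le1/2$ where $\rho\ge4N\ell$.

Each point with $\rho=(1+3\delta)\ell$ can be joined to $\{\rho\ge4N\ell\}$ by a path of length at most $C\ell$ in $\{\rho\ge(1+3\delta)\ell\}$: follow a ray, going around the disjoint balls $B(x_j,(1+3\delta)\ell)$ along their boundaries. Harnack's inequality gives $1-V\ge c$ on $\{\rho=(1+3\delta)\ell\}$. Comparing with radial harmonic functions on annuli, we see that the measure $-\Delta V$ has density at least $c/\ell$ on each sphere $\{|x-x_j|=(1+2\delta)\ell\}$.

Let $\varphi$ be a radial mollifier which is positive exactly on $B(0,2\delta)$, and let $\widetilde V=\ell^{-d}\varphi(\cdot/\ell)*V$. Then $\widetilde V$ is superharmonic and equals $1$ on $\{\rho\le\ell\}$. Moreover,
\[
\Delta\widetilde V\le-c\ell^{-2}\quad\text{on the shell }\{(1+\delta)\ell\le\rho\le(1+3\delta)\ell\}.
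\]
By \eqref{cap} and interior estimates for harmonic functions, $\widetilde V$ is adapted. Next define
\[
\Sigma(x)=\sum_j\Big(\frac\ell{|x-x_j|}\Big)^{1/2},\qquad g(r)=-\ell^{-2}\int_0^r(r-s)W(s)\,ds .
\]
Since $d>5/2$, we have $\Delta\Sigma\le-c\ell^{-2}w$ on $\{\rho\ge\ell\}$. The function $W$ is non-decreasing on $[0,\ell]$ and comparable to $1$ on $[\ell,2\ell]$. So for $r\le2\ell$,
\[
g''=-\ell^{-2}W,\qquad 0\le-g'/r\le C\ell^{-2}W,\qquad|g|\le CW .
\]
With $\chi$ as in Section \ref{sec:mot} and a small constant $\epsilon_1>0$, put
\[
\Gamma=\widetilde V+\epsilon_1\big[\chi(\rho/\ell)\,g(\rho)+(1-\chi(\rho/\ell))\,\Sigma\big].
\]
The bracket is adapted. Its Laplacian is at most $-c\ell^{-2}w$ off the shell and at most $C\ell^{-2}$ on it. For small $\epsilon_1$ this gives (b), and (a) follows from \eqref{cap}.

For (c), change the centers and the radius by at most $s\ell$, with $s$ small, and let $V'$ be the new potential. By \eqref{cap}, $V'\ge1-Cs$ where $V=1$. The maximum principle gives $V'\ge(1-Cs)V$ everywhere, and the same holds with $V$ and $V'$ exchanged. The change of the mollifier contributes at most $Cs\omega$. So $\widetilde V(x)$ has local Lipschitz constant at most $C\omega(x)/\ell$, and this constant is zero where $\rho<\ell$.

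Finally, $|\partial_\ell W|\le2|\partial_rW|$ for $r\le2\ell$. Hence
\[
|\partial_\ell g(r)|\le\frac{2|g(r)|}\ell+\frac C\ell\int_0^r|\partial_sW|\,ds\le\frac{CW(r)}\ell .
\]
The other derivatives of the bracket with respect to $(\mathbf x,\ell)$ are bounded by $C\tilde w/\ell$ directly.
\end{proof}

\subsection{Stationary States}\label{apx:st}
\begin{proof}(\textbf{Lemma \ref{lem:st}})
Let $U\in\St$ and $\phi=\K*U$. Then $U^m$ is Lipschitz, and $\phi$ is radial with $\phi'(r)<0$ for $r>0$. The set $\{U>0\}$ is a ball or all of $\R^d$, and $m'U^{m-1}-\phi$ is constant on it. Approaching its boundary, or infinity, we find
\begin{equation}\label{EL}
m'U^{m-1}=(\phi-\theta)_+\qquad\text{for some }\theta\ge0 .
\end{equation}
By \eqref{Kbd}, for every $r>0$,
\begin{equation}\label{split}
U(x)^{m-1}\le Cr^{d-\nu}\sup_{B(x,r)}U+CMr^{-\nu}.
\end{equation}
Take $x=0$ and $r=U(0)^{-1/d}$. Then $U(0)^{m-1}\le CU(0)^{\nu/d}$, which bounds $U(0)$ from below because $\nu>\beta$. Next take $r=|x|/2$ and use $U(y)\le CM|y|^{-d}$, which holds by monotonicity. This gives $U(x)^{m-1}\le C|x|^{-\nu}$.
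\end{proof}

\begin{proof}(\textbf{Lemma \ref{lem:count}})
Let $M'>0$, $U\in\St(M')$ and $q=1/(m-1)>1$. By \eqref{EL}, $\phi$ is a positive radial solution, vanishing at infinity, of
\begin{equation}\label{ode}
\Delta\phi+n(\phi)=0,\qquad n(s)=s\,(\tau(s)-1),\qquad\tau(s)=s^{-1}\big((s-\theta)_+/m'\big)^q .
\end{equation}

\emph{Step 1: $\theta$ determines $U$.} Serrin and Tang \cite{ST} proved that for $d\ge3$ there is at most one such solution under the following conditions: $n$ is continuous, $n\le0$ on some interval $(0,s_*]$, and on $(s_*,\infty)$ the function $n$ is positive and $C^1$ with $sn'/n$ non-increasing. Here $\tau$ increases from $0$ to $\infty$ on $(\theta,\infty)$. Where $\tau>1$,
\[
\frac{sn'}n=1+\Big(\frac{qs}{s-\theta}-1\Big)\frac\tau{\tau-1},
\]
and both factors are positive and non-increasing. So the conditions hold.

\emph{Step 2: compactness.} Using the exponent $d-2$ in place of $\nu$ in \eqref{split} gives $U(0)^{m-1}\le CU(0)^{1-2/d}$. Since $m>2-2/d$, the set $\St(M')$ is bounded in $L^\infty$, and so the functions $U^m$ are uniformly Lipschitz. By Lemma \ref{lem:st}, $\St(M')$ is compact in $L^1\cap L^\infty$. Hence its image $X\subset\R^2$ under $U\mapsto(\phi(0),\theta)$ is compact. By Step 1, the coordinate $\theta$ is injective on $X$.

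\emph{Step 3: $X$ is real analytic where $\theta>0$.} At such a point of $X$, the function $\phi$ crosses the level $\theta$ transversally. Also $\phi''(0)<0$, since otherwise $\phi$ would be constant. For nearby $(\alpha,\theta)$, the radial solution of \eqref{ode} with $\phi(0)=\alpha$ therefore decreases until it reaches $\theta$, at some radius $r_*$.

As long as $\phi>\theta$, this solution depends analytically on $(\alpha,\theta)$. Near $r_*$ we take $s=\phi-\theta$ as the independent variable. The radius $r$, the slope $z=\phi'$ and the enclosed mass $\mathcal M$ satisfy
\[
\frac{dr}{ds}=\frac1z,\qquad\frac{dz}{ds}=\frac{\theta+s-(s/m')^q}z-\frac{d-1}r,\qquad
\frac{d\mathcal M}{ds}=\frac{|\mathbb S^{d-1}|\,r^{d-1}(s/m')^q}z .
\]
The right sides are continuous in $s\ge0$ and analytic in the other variables. So the values $r_*,z_*,\mathcal M_*$ at $s=0$ are analytic in $(\alpha,\theta)$. For $r>r_*$ a decaying solution must be a multiple of $k$. Hence $X$ is given locally by the analytic equations $z_*k(r_*)=\theta k'(r_*)$ and $\mathcal M_*=M'$.

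\emph{Step 4.} Near any of its points, a planar real analytic set with empty interior consists of that point and an even number of otherwise disjoint arcs issuing from it \cite{Sul}. Suppose that $X$ has a non-isolated point with $\theta>0$. The non-isolated points form a compact set, so we can choose one at which $\theta$ is maximal. At least two arcs issue from it. Being injective, $\theta$ is strictly monotone along the union of two of them, which contradicts maximality.

Thus all points of $X$ with $\theta>0$ are isolated, and at most one has $\theta=0$. So $X$, and hence $\St(M')$, is at most countable.
\end{proof}

\end{document}
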